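\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\e}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\de}{\mathrm d}
\newcommand{\gsf}{g^{\mathrm{sf}}}
\newcommand{\half}{\tfrac12}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Bis}{Bis}

\begin{document}

\title{Hitchin's metric and the semiflat metric at all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare Hitchin's metric $g$ on the moduli space of $\mathrm{SL}(2)$-Higgs bundles with the semiflat metric $\gsf$, without assuming that the Higgs field is large. On the Hitchin section we express $\gsf-g$ exactly as the minimum of a positive energy of vector fields. We deduce that $g<\gsf\le(1+AK_2(4M))\,g$ there, where $M$ is the length of the shortest saddle connection, $K_2$ is a Bessel function and $A$ is an absolute constant, and that $g/\gsf$ increases along every ray. On the whole regular locus we obtain a two-sided bound with $K_4$ in place of $K_2$. Both Bessel functions are optimal, the second in genus at least $3$.
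\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary}
Let $\cM$ be the moduli space of stable $\mathrm{SL}(2)$-Higgs bundles on a compact Riemann surface $C$, and let $g$ be its hyperk\"ahler metric \cite{Hit87a}. The Hitchin fibration maps $\cM$ to the space $\cB$ of holomorphic quadratic differentials, and the Hitchin section embeds $\cB$ back into $\cM$. Over the differentials with simple zeros there is a second, explicit metric $\gsf$. The conjecture of Gaiotto, Moore and Neitzke \cite{GMN10,GMN13} implies that over a ray $\{t\phi\}$
\begin{equation}\label{eq:prediction}
g=\gsf+O\bigl(\e^{-4\alpha\sqrt t}\bigr)\qquad(t\to\infty)
\end{equation}
for all $\alpha<M(\phi)$, where $M(\phi)$ is the length of the shortest saddle connection of $\phi$.

After the polynomial estimates of \cite{MSWW}, Dumas and Neitzke \cite[Theorem 1]{DN} proved \eqref{eq:prediction} on the Hitchin section for $\alpha<\half M(\phi)$. Exponential decay on the whole regular locus is due to Fredrickson \cite{Fre} and Mochizuki \cite{Moc23}; see \cite{FMSW} for the parabolic case and \cite{HHL} for certain loci with singular spectral curves. The closest earlier result is that of Mochizuki \cite{Moc24}. He reaches every $\alpha<M(\phi)$ for Higgs bundles with a symmetric pairing, which include the Hitchin section. For general Higgs bundles he does so up to an auxiliary term, which he bounds with half the exponent.

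These results concern the limit $t\to\infty$. Here we prove inequalities which hold at every point. On the Hitchin section we show that
\begin{equation}\label{eq:intro}
g<\gsf\le\bigl(1+AK_2(4M)\bigr)\,g ,
\end{equation}
with one constant $A$ for all genera, all $C$ and all $\phi$. Multiple zeros are allowed, provided the tangent vector does not split them. The function $K_2(4M)$ has order $M^{-2}$ for small $M$ and $M^{-1/2}\e^{-4M}$ for large $M$, and on each ray it gives the true order of the relative error for all $0<t<\infty$. The convergence along rays is strictly monotone, and we find its exact order in each tangent direction.

On the whole regular locus we show that $g$ and $\gsf$ agree up to a factor $1+A'K_4(4M)$, with $A'$ depending only on the genus. Along the way we find that the Hitchin fibration is a $1$-Lipschitz retraction onto the Hitchin section, which therefore has nonnegative bisectional curvature. These results are Theorems \ref{thm:main}--\ref{thm:retract}.

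\subsection{The strategy}
On the Hitchin section, Hitchin's equation becomes the sinh-Gordon equation for a positive function $w$ on the flat surface $(C,\abs\phi)$. This function has size roughly $\e^{-4r}$ at distance $r$ from the zeros. A tangent vector $\dot\phi$ and a vector field $X$ on $C$ determine a closed $1$-form $\omega_X$ on the spectral curve. Its integral along a saddle connection is the variation of the period of that saddle connection, whatever $X$ is. We show that $\gsf-g$ is the minimum over $X$ of a weighted $L^2$ norm of $\omega_X$. The weights are positive and increasing in $w$, and have size $w^2$ for small $w$.
\begin{itemize}
\item The sign and the monotonicity follow at once from the form of the weights.
\item For the upper bound we choose $X$ so that $\omega_X$ is concentrated where two zeros are almost equally close. There $r\ge M/2-1$, so the weight is at most about $\e^{-4M}$.
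\item For the lower bound we note that $\omega_X$ cannot be small all along a saddle connection whose period varies.
\end{itemize}
Away from the Hitchin section, the same vector fields give nearly harmonic representatives of all tangent vectors.

\subsection{Outline}
In \S\S\ref{sec:background}--\ref{sec:estimates} we fix notation and state the results. We prove the variational formula in \S\ref{sec:formula}, and combine it with the maximum principle in \S\ref{sec:comparison}. In \S\S\ref{sec:flat}--\ref{sec:w} we collect estimates for the flat metric and for $w$. We bound the energy from above and below in \S\S\ref{sec:test}--\ref{sec:lower}, and prove the two main estimates in \S\S\ref{sec:final}--\ref{sec:full}.

\subsection{Origin of the method}
The use of holomorphic vector fields near the zeros, together with Stokes's theorem, comes from \cite[\S\S8--9]{DN}. Mochizuki \cite{Moc23} expressed a version of it through the operator $D'$ below, and the representatives in \S\ref{sec:full} are variants of his. Our new step is to allow arbitrary vector fields on all of $C$. Lemma \ref{lem:monotone} goes back to Wolf \cite{Wolf} and Lemma \ref{lem:dominate} to Deroin and Tholozan \cite{DT}; we include short proofs. The bounds on $w$ refine those of \cite{Min,DN}.

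The inequality in Theorem \ref{thm:retract} is an infinitesimal relative of a theorem of Tholozan \cite{Tho}, by which a certain difference of energy functionals on Teichm\"uller space is smallest where the two Hopf differentials agree. For the link between the Levi form of the energy and the Hitchin fibration see \cite{Tos,Hit26}.

\subsection{Outlook}
We have not looked for the best constant $A$, and we do not compute the leading coefficient of $\gsf-g$. We do not know whether $A'$ must depend on the genus, or whether $K_4$ is optimal at small scales in genus $2$. It would also be interesting to know whether $g<\gsf$ on the Hitchin section in higher rank. Our proof of equality in the variational formula is special to rank $2$.

\section{Background}\label{sec:background}

\subsection{Higgs bundles and harmonic metrics}
Throughout, $C$ has genus at least $2$. A point of $\cM$ is a stable pair $(\cE,\varphi)$, with $\cE$ of rank $2$ and trivialized determinant, and $\varphi$ traceless. The Hitchin fibration is
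\[
\pi:\cM\to\cB=H^0(C,K_C^2),\qquad \phi=\pi(\cE,\varphi)=\half\tr\varphi^2 .
\]
In a coordinate $z=x+\I y$ we write $\varphi=\Phi\,\de z$ and $\phi=P\,\de z^2$, so that $\Phi^2=P$. The Chern connection $\nabla$ of the harmonic metric $h$ satisfies \cite{Hit87a}
\begin{equation}\label{eq:hitchin}
[\nabla_z,\nabla_{\bar z}]+[\Phi,\Phi^\dagger]=0 .
\end{equation}
For endomorphisms we put $\langle\xi,\xi'\rangle=\tr(\xi\xi'^\dagger)$. The \emph{energy density} is $\rho=\half\abs\Phi^2\ge\abs P$.

\subsection{The hyperk\"ahler metric}
We use the Hodge theory of Higgs bundles \cite{Hit87a,Sim}. For a traceless endomorphism $\xi$, and a $1$-form $v=v_z\de z+v_{\bar z}\de\bar z$ with traceless values, set
\begin{gather*}
D'\xi=\nabla_z\xi\,\de z+[\Phi^\dagger,\xi]\,\de\bar z,\qquad
D''\xi=[\Phi,\xi]\,\de z+\nabla_{\bar z}\xi\,\de\bar z,\\
\norm v^2=4\int_C\bigl(\abs{v_z}^2+\abs{v_{\bar z}}^2\bigr)\,\de x\,\de y .
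\end{gather*}
We call $v$ \emph{closed} if $\nabla_{\bar z}v_z=[\Phi,v_{\bar z}]$, which means that $v$ is orthogonal to every $D'\xi$. We call it \emph{coclosed} if $\nabla_zv_{\bar z}=[\Phi^\dagger,v_z]$, which means that it is orthogonal to every $D''\xi$. The forms $D''\xi$ are closed and the forms $D'\xi$ are coclosed. Integration by parts and \eqref{eq:hitchin} give $\norm{D'\xi}=\norm{D''\xi}$. Hence for closed $v$
\begin{equation}\label{eq:pythagoras}
\norm v^2=\norm{v-D'\xi}^2-\norm{D''\xi}^2 .
\end{equation}
By approximation this holds for Lipschitz $\xi$ and weakly closed $v\in L^2$.

A tangent vector to $\cM$ is a closed form modulo the image of $D''$, and $\de\pi(v)=\tr(\Phi v_z)\,\de z^2$. Its squared length $g(v)$ is the least value of $\norm v^2$ in the class. The minimum is attained by the \emph{harmonic} representative, which is both closed and coclosed. The holomorphic symplectic form is
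\begin{equation}\label{eq:Omega}
\Omega(v,v')=4\int_C\tr\bigl(v_zv'_{\bar z}-v_{\bar z}v'_z\bigr)\,\de x\,\de y .
\end{equation}
If $v$ is harmonic then so is $v_{\bar z}^\dagger\de z-v_z^\dagger\de\bar z$. Thus $\Omega$ is a $g$-isometry from $T\cM$ to $T^*\cM$.

\subsection{The Hitchin section}
We identify $\phi\in\cB$ with the Higgs bundle $K_C^{1/2}\oplus K_C^{-1/2}$ on which
\begin{equation}\label{eq:section}
\Phi=\begin{pmatrix}0&P\\1&0\end{pmatrix}.
\end{equation}
This differs from the convention of \cite{DN} by the isometry $\phi\mapsto-\phi$; the normalization of $g$ is the same. Here $h=\diag(\e^{-u},\e^u)$. With $H=\diag(1,-1)$ we have
\begin{equation}\label{eq:u}
u_{z\bar z}=G(u):=\e^{2u}-\e^{-2u}\abs P^2,\qquad[\Phi^\dagger,\Phi]=G(u)H .
\end{equation}
The harmonic representative of $\dot\phi=\dot P\,\de z^2$ is
\begin{equation}\label{eq:harmonic}
v=\begin{pmatrix}0&\dot P\\0&0\end{pmatrix}\de z+D''(\half FH)
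=\begin{pmatrix}0&\dot P-PF\\F&0\end{pmatrix}\de z+\half F_{\bar z}H\,\de\bar z .
\end{equation}
Indeed this form is coclosed exactly when $F_{z\bar z}-4\rho F=-2\e^{-2u}\bar P\dot P$, and that equation has a unique smooth solution $F$ on $C$.

For $\phi\ne0$ define, away from the zeros,
\[
w=u-\half\log\abs P,\qquad c=\cosh2w=\rho/\abs P .
\]
In a \emph{natural coordinate} $\zeta$, one in which $\phi=\de\zeta^2$, equation \eqref{eq:u} reads
\begin{equation}\label{eq:w}
\Delta w=8\sinh2w .
\end{equation}
By \cite[\S6.1]{DN}, $w\ge0$, and $\e^{2u}\abs{\de z}^2$ is at least the metric of curvature $-4$ on $C$. The strong maximum principle gives $w>0$. So $G(u)>0$ on all of $C$, and this is also true when $\phi=0$.

\section{Metric estimates}\label{sec:estimates}

\subsection{The semiflat metric}
Let $\phi\ne0$. Let $\varpi:\Sigma\to C$ be the normalized spectral double cover, which may be disconnected, and let $\lambda=\sqrt\phi$ be its tautological $1$-form. To $\dot\phi\in\cB$ we attach $a=\dot\phi/2\phi$ and $\nu=a\lambda$, and we put
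\begin{equation}
\gsf_\phi(\dot\phi)=2\int_C\frac{\abs{\dot\phi}^2}{\abs\phi}=8\norm a^2 .
\end{equation}
Integrals and $L^2$ norms of functions refer to the area form of $\abs\phi$ unless another measure is shown. The value $\gsf_\phi(\dot\phi)$ is finite exactly when $\nu$ is holomorphic. We call $\dot\phi$ \emph{tangential} if $a$ has at most simple poles. This says that $\dot\phi$ does not split any zero to first order, and it implies that $\nu$ is holomorphic. If $\phi$ has simple zeros, every $\dot\phi$ is tangential.

Let $\cM'\subset\cM$ be the locus where $\phi$ has simple zeros. There $\cE=\varpi_*(N\otimes\varpi^*K_C^{1/2})$ for a flat unitary line bundle $N$ in the Prym variety of $\Sigma$ \cite{Hit87b}. A path in $\cM'$ is \emph{horizontal} if the holonomy of $N$ is constant along it. Every tangent vector $v$ is the sum of the horizontal lift of some $\dot\phi$ and a vertical vector. The latter varies $\bar\partial_N$ by $\overline{\nu'}$, where $\nu'=a'\lambda$ is attached to a second differential $\dot\phi'$. The semiflat metric on $\cM'$ is \cite{Freed,Moc23}
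\begin{equation}
\gsf(v)=8\norm a^2+8\norm{a'}^2 .
\end{equation}

\subsection{Threshold, radius and periods}
Lengths on $C$ are measured in the flat metric $\abs\phi$. We write $\ell_\gamma$ for the length of a saddle connection $\gamma$, and $M=M(\phi)$ for the least $\ell_\gamma$. Unlike \cite{DN}, we keep this definition when $\phi$ has multiple zeros. The radius $r(z)$ is the distance from $z$ to the zeros. We put $\dot Z_\gamma=\int_\gamma\nu$, which is defined up to sign by lifting $\gamma$ to $\Sigma$.

We write $\lesssim$ and $\asymp$ for comparison up to positive constants, which are absolute unless we say otherwise. For $j=2,4$ the modified Bessel functions satisfy
\begin{equation}\label{eq:bessel}
K_j(x)\asymp(x^{-j}+x^{-1/2})\,\e^{-x}\qquad(0<x<\infty).
\end{equation}

\subsection{The estimates}
Our main result is the following.

\begin{thm}\label{thm:main}
There is an absolute constant $A$ such that the following hold for every $C$, every $\phi\ne0$ and every tangential $\dot\phi\neq0$.
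\begin{enumerate}
\item[(i)] We have $0<\gsf_\phi(\dot\phi)-g_\phi(\dot\phi)\le A\,K_2(4M(\phi))\,g_\phi(\dot\phi)$.
\item[(ii)] The ratio $g_{t\phi}(\dot\phi)/\gsf_{t\phi}(\dot\phi)$ increases strictly from $0$ to $1$ as $t$ goes from $0$ to $\infty$.
\item[(iii)] Some saddle connection of $\phi$ has $\dot Z_\gamma\ne0$. If $L$ is the least length of such a saddle connection, then, with constants depending on $\phi$ and $\dot\phi$,
\[
\frac{\gsf_{t\phi}(\dot\phi)}{g_{t\phi}(\dot\phi)}-1\asymp K_2(4L\sqrt t)\qquad(0<t<\infty).
\]
\end{enumerate}
\end{thm}

For $\dot\phi=\phi$ we have $L=M(\phi)$, so (i) is sharp along the whole of every ray. In the form used in \cite{DN}, part (iii) says that $(\gsf_{t\phi}-g_{t\phi})(\dot\phi)\asymp t^{-5/4}\e^{-4L\sqrt t}$ for $t\ge1$. If $\dot\phi$ is not tangential there is no exponential decay; see Lemma \ref{lem:nontangential}.

\begin{thm}\label{thm:full}
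There is a constant $A'$, depending only on the genus, such that on all of $T\cM'$
\[
\bigl(1+A'K_4(4M)\bigr)^{-1}\gsf\le g\le\bigl(1+A'K_4(4M)\bigr)\gsf .
\]
The order of $K_4(4M)$ is optimal as $M\to\infty$, and also as $M\to0$ if the genus is at least $3$.
\end{thm}

Theorem \ref{thm:main} rests on an exact formula. For a vector field $X=\psi\,\partial_z$ we write $\cL_X\phi=(\psi P_z+2\psi_zP)\,\de z^2$ and $\abs{\bar\partial X}=\abs{\psi_{\bar z}}$.

\begin{thm}\label{thm:formula}
If $\phi\ne0$ and $\gsf_\phi(\dot\phi)<\infty$, then $\delta:=\gsf_\phi(\dot\phi)-g_\phi(\dot\phi)$ is given by
\begin{equation}\label{eq:formula}
\delta=\min_X\,8\int_C\left(\Bigl(1-\frac1c\Bigr)\Bigl|\frac{\dot\phi-\cL_X\phi}{2\phi}\Bigr|^2+(c-1)\abs{\bar\partial X}^2\right).
\end{equation}
The minimum is over Lipschitz vector fields on $C$, and it is attained by a smooth one.
\end{thm}

\begin{thm}\label{thm:retract}
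For every $v\in T\cM$ we have $g(\de\pi(v))\le g(v)$, where $\de\pi(v)$ is regarded as a tangent vector to the Hitchin section. The Hitchin section has nonnegative holomorphic bisectional curvature.
\end{thm}

\section{The variational formula}\label{sec:formula}

\begin{lem}\label{lem:dual}
Let $v$ be a tangent vector at a point of $\cM$ with $\varphi\not\equiv0$, and let $\de\pi(v)=\dot P\,\de z^2$. For every Lipschitz vector field $X=\psi\,\partial_z$,
\begin{equation}\label{eq:dual}
g(v)\ge\int_C\Bigl(\frac2\rho\,\abs{\dot P-\psi P_z-2\psi_zP}^2-8\rho\,\abs{\psi_{\bar z}}^2\Bigr)\de x\,\de y .
\end{equation}
If $v$ is tangent to the Hitchin section, then equality holds for some smooth $X$.
\end{lem}

\begin{proof}
Take $v$ harmonic, and put $\xi=\psi\Phi$ and $b=v-D'\xi$. Then
\[
D''\xi=\psi_{\bar z}\Phi\,\de\bar z,\qquad\tr(\Phi b_z)=\dot P-\psi P_z-2\psi_zP .
\]
In \eqref{eq:pythagoras}, discard $\abs{b_{\bar z}}^2$ and use $\abs{\tr(\Phi b_z)}^2\le2\rho\abs{b_z}^2$. This gives \eqref{eq:dual}.

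Now let $v$ be as in \eqref{eq:harmonic}. Since $G(u)$ is a positive density, $\psi=F_{\bar z}/2G(u)$ defines a smooth vector field on $C$. For this field $b_{\bar z}=0$, by \eqref{eq:u}. As $b$ is coclosed, it follows that $[\Phi^\dagger,b_z]=0$. A traceless $2\times2$ matrix commuting with the nonzero traceless matrix $\Phi^\dagger$ is a multiple of it. So both estimates above are equalities.
\end{proof}

To $X$ we attach the closed form $\omega=\omega_X=\nu-\de(\lambda(X))$ on $\Sigma$. Here $\lambda(X)=\psi\sqrt P$ is a Lipschitz function which vanishes over the zeros. Hence
\begin{equation}\label{eq:periods}
\int_\gamma\omega_X=\dot Z_\gamma
\end{equation}
for smooth $X$. In a natural coordinate, with $X=\psi\,\partial_\zeta$,
\[
\omega=p\,\de\zeta+q\,\de\bar\zeta,\qquad p=a-\psi_\zeta=\frac{\dot\phi-\cL_X\phi}{2\phi},\qquad q=-\psi_{\bar\zeta}.
\]
We write $\abs\omega^2=\abs p^2+\abs q^2$.

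\begin{proof}[Proof of Theorem \ref{thm:formula}]
Stokes's theorem gives $\int_\Sigma\omega\wedge\bar\omega=\int_\Sigma\nu\wedge\bar\nu$, that is,
\begin{equation}\label{eq:stokes}
\int_C\bigl(\abs p^2-\abs q^2\bigr)=\norm a^2 .
\end{equation}
Lemma \ref{lem:dual} says that
\begin{equation}\label{eq:max}
g_\phi(\dot\phi)=\max_X\,8\int_C\bigl(c^{-1}\abs p^2-c\abs q^2\bigr).
\end{equation}
Subtract \eqref{eq:max} from $8$ times \eqref{eq:stokes}.
\end{proof}

\section{Comparison principles}\label{sec:comparison}

\subsection{Along a ray}

\begin{lem}\label{lem:monotone}
If $0<s<t$, then $w(t\phi)<w(s\phi)$ away from the zeros.
\end{lem}

\begin{proof}
Put $u_t=u(t\phi)-\half\log t$. Then $(u_t)_{z\bar z}=tG(u_t)>0$, where $G$ is formed with $\phi$. The difference $u_t-u_s=w(t\phi)-w(s\phi)$ is smooth on $C$. Suppose its maximum is nonnegative. Since $G$ is increasing, at that point $0\ge tG(u_t)-sG(u_s)\ge(t-s)G(u_s)>0$, a contradiction.
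\end{proof}

\subsection{Along a fiber}

\begin{lem}\label{lem:dominate}
On each fiber of $\pi$, the density $\rho$ is pointwise largest on the Hitchin section.
\end{lem}

\begin{proof}
Let $s_1\ge s_2$ be the singular values of $\Phi$. Then $s_1s_2=\abs P$ and $2\rho=s_1^2+s_2^2$, so it suffices to prove $\log s_1\le u$. Suppose that $\log s_1-u$ has a positive maximum at $z_0$. Choose local holomorphic sections $e$ of $\cE$ and $e^*$ of $\cE^*$ which at $z_0$ have unit length and zero covariant derivative, and satisfy $\abs{e^*(\Phi e)}=s_1$. Then
\[
k=\log\abs{e^*(\Phi e)}-\log\abs e-\log\abs{e^*}\le\log s_1,
\]
with equality at $z_0$. The first term of $k$ is harmonic. Using \eqref{eq:hitchin} and $\Phi\Phi^\dagger+\Phi^\dagger\Phi=s_1^2+s_2^2$, we find at $z_0$
\[
(\log\abs e)_{z\bar z}=\half\bigl(\abs{\Phi^\dagger e}^2-\abs{\Phi e}^2\bigr)=\half(s_2^2-s_1^2),
\]
and the same holds for $e^*$. So $k_{z\bar z}=s_1^2-s_2^2=G(k)>G(u)=u_{z\bar z}$ at a local maximum of $k-u$. This is impossible.
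\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:retract}]
If $\varphi\equiv0$ then $\de\pi=0$. Otherwise apply \eqref{eq:dual} to $v$, with the field $X$ which gives equality for $\de\pi(v)$. The right side of \eqref{eq:dual} is decreasing in $\rho$, so Lemma \ref{lem:dominate} gives the inequality.

Thus $\cB$ is a $1$-Lipschitz retract of $\cM$. In particular it is totally geodesic, and at $x\in\cB$ the projection $\de\pi$ is orthogonal. Let $I,J$ be the first two complex structures of $\cM$. By \eqref{eq:Omega} and \eqref{eq:harmonic}, $\cB$ is complex Lagrangian. So the fiber through $x$ is smooth at $x$, with tangent space $JT_x\cB$.

Let $U,Y\in T_x\cB$. Choose a complex linear function $l$ on $\cB$ such that $\re(l\circ\pi)$ has gradient $Y$ at $x$, and put $\vartheta=\de(l\circ\pi)$. By the inequality just proved, the restriction of $\abs\vartheta^2$ to the fiber is maximal at $x$. Its Levi form is therefore nonpositive on $JU$. Bochner's formula writes this Levi form as a positive combination of $\abs{\nabla_{JU}\vartheta}^2$ and the bisectional curvature $\Bis(JU,Y)$. Hence $\Bis(JU,Y)\le0$. The curvature $R$ is $J$-invariant, so $R(JU,IJU)=-R(U,IU)$. This gives $\Bis(U,Y)=-\Bis(JU,Y)\ge0$.
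\end{proof}

\section{Flat geometry}\label{sec:flat}

\subsection{Segments}
A \emph{segment} from $z$ is a straight path from $z$ to a zero, with no zero in its interior. There are finitely many of any bounded length. If $z$ is not a zero, let $S(z)$ be the set of segments $\sigma$ from $z$ with length $\abs\sigma<r(z)+1$.

Fix $z$ and $R$, and order the segments from $z$ of length less than $R$ cyclically by direction. Suppose two consecutive ones, of lengths $d_1\le d_2$, make an angle $\theta<\pi$. The open sector of radius $R$ between them meets no zero. So they span an immersed Euclidean triangle whose third side is a saddle connection, and
\begin{equation}\label{eq:triangle}
M\le d_2-d_1+d_1\theta .
\end{equation}
If $z$ is not a zero, the same holds for $\theta=\pi$, with a degenerate triangle.

\begin{lem}\label{lem:count}
The following hold.
\begin{enumerate}
\item[(a)] From a point which is not a zero there is at most one segment shorter than $M/2$, and there are at most five shorter than $M$.
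\item[(b)] If $M\ge2$, then $\#S(z)\lesssim1+r(z)/M$.
\item[(c)] The saddle connections shorter than $3M/2$ leave each zero in directions at least $1/3$ apart.
\end{enumerate}
\end{lem}

\begin{proof}
Two segments shorter than $M/2$ would produce a saddle connection shorter than $M$. If $d_2<M$, the third side of the triangle is strictly the longest, so $\theta>\pi/3$. This proves (a). Parts (b) and (c) follow from \eqref{eq:triangle}.
\end{proof}

\subsection{Cones}
Let $z_i$ be a zero, of order $n$. The cone $D_i$ of angle $(n+2)\pi$ and radius $M$ maps to $C$ by a local isometry taking its vertex to $z_i$. By Lemma \ref{lem:count}(a), the cones together cover each point at most five times, and their parts of radius $M/2$ are disjoint and embedded.

Let $\dot\phi$ be tangential. On $D_i$ we can write $\phi=z^n\de z^2$ and $\dot\phi=\sum_{j\ge0}c_jz^{n-1+j}\de z^2$. The holomorphic vector field
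\[
X_i=\sum_{j\ge0}\frac{c_j}{n+2j}\,z^j\,\partial_z
\]
satisfies $\cL_{X_i}\phi=\dot\phi$. So $\omega_X$ vanishes on any open set where $X=X_i$. In the natural coordinate $\zeta$ centered at the vertex, $X_i=\chi_i\partial_\zeta$ with $\chi_i'=a$. The function $\chi_i$ is a series in the powers $\zeta^{(n+2j)/(n+2)}$. These powers are orthogonal on circles about the vertex, and all the exponents are at least $1/3$. Comparing term by term, we get
\begin{gather}
\sum_i\int_{D_i}\abs{\chi_i}^2\le9M^2\sum_i\int_{D_i}\abs a^2\le45M^2\norm a^2,\label{eq:hardy}\\
\int_{r<M/4}\abs a^2\le2^{-2/3}\int_{r<M/2}\abs a^2\le\tfrac23\norm a^2.\label{eq:mass}
\end{gather}

\begin{lem}\label{lem:sumperiods}
For tangential $\dot\phi$ we have $\sum_{\ell_\gamma<3M/2}\abs{\dot Z_\gamma}^2\lesssim\norm a^2$.
\end{lem}

\begin{proof}
If $\gamma$ joins $z_i$ to $z_j$, then $\abs{\dot Z_\gamma}\le\abs{\chi_i}+\abs{\chi_j}$, evaluated at the midpoint of $\gamma$. The flat disk of radius $M/4$ about the midpoint lies in $D_i$. By Lemma \ref{lem:count}(c) these disks have bounded overlap in $D_i$. Now apply the mean value inequality and \eqref{eq:hardy}.
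\end{proof}

\section{Estimates for the function \texorpdfstring{$w$}{w}}\label{sec:w}

\subsection{Rough bounds}

\begin{lem}\label{lem:rough}
We have $c\le\e^{2w}\le1+r^{-2}$.
\end{lem}

\begin{proof}
Take an immersed flat disk $\abs\zeta<R$ about $z$, with $R<r(z)$. Put $k^2=1+R^{-2}$ and $b=\log\bigl(kR^2/(R^2-\abs\zeta^2)\bigr)$. Then
\[
\Delta b=4(1-k^{-2})\e^{2b}\le4(1-k^{-4})\e^{2b}\le8\sinh2b,
\]
and $b\to\infty$ at the boundary. The maximum principle gives $w\le b$. Evaluate at the center and let $R\to r(z)$.
\end{proof}

\subsection{Exponential bounds}
Define the function
\[
W=(1+r/M)\,r^{-1/2}\e^{-4r}.
\]

\begin{lem}\label{lem:wupper}
Where $r\ge2$ we have $w\lesssim W$, and hence $c-1\lesssim W^2$.
\end{lem}

\begin{proof}
By \eqref{eq:w}, $\Delta w\ge16w$. Consider the immersed circle $\Gamma$ of radius $R=r(z)-1$ about $z$. Comparing circular means of $w$ with the radial solution $I_0(4\abs\zeta)$ of $\Delta b=16b$ gives
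\begin{equation}\label{eq:mean}
w(z)\le\frac1{2\pi R\,I_0(4R)}\int_\Gamma w\,\abs{\de\zeta}\lesssim r(z)^{-1/2}\e^{-4r(z)}\int_\Gamma w\,\abs{\de\zeta}.
\end{equation}
Since $w\lesssim1$ where $r\ge1$, a first consequence is that $w\lesssim\e^{-3r}$ there.

Cut $\Gamma$ into $O(1+r(z)/M)$ arcs of length at most $M/4$. By \eqref{eq:mean} it is enough to bound the integral of $\e^{-3r}$ over each arc. If $r\ge M/4$ on the arc, the integral is at most $M\e^{-3M/4}\lesssim1$. Otherwise the arc stays within $M/2$ of one zero, so along it $r=\abs{\zeta-\zeta_0}$ for a fixed point $\zeta_0$ of the plane. The integral is again bounded, because a circle meets a disk of radius $s$ in length at most $2\pi s$.
\end{proof}

\begin{lem}\label{lem:wlower}
We have $w\gtrsim(1+r)^{-1/2}\e^{-4r}$ everywhere, and $c-1\gtrsim r^{-1/2}$ where $r\le1$.
\end{lem}

\begin{proof}
Let $b(r)$ be decreasing on an interval, with $b''+b'/r\ge8\sinh2b$. We claim that $w-b(r)$ has no negative interior minimum. At such a point choose a shortest segment, and let $d\ge r$ be the length of its deformation to nearby points. Then $w-b(d)$ is smooth and has a local minimum at the same point. But its Laplacian there is at most $8\sinh2w-8\sinh2b<0$.

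First take $b=\frac14\bigl(4r-1-\log4r\bigr)$ on $0<r\le\frac14$. Here $b''+b'/r=1/r\ge4\e^{2b}$ and $b(\frac14)=0$. At a zero of order $n$ we have $w=-\frac n{n+2}\log r+O(1)$, so $w-b\to+\infty$. Hence $w\ge b$.

Next take $b=\epsilon r^{-1/2}\e^{-4r}$ on $r\ge\frac18$, for which $b''+b'/r=(16+1/(4r^2))b$. For a small absolute $\epsilon$, this is at least $8\sinh2b$, and $b\le w$ on $\{r=\frac18\}$ by the first step. Hence $w\ge b$ again. The two bounds imply the lemma.
\end{proof}

\section{Test vector fields}\label{sec:test}

In this section $\dot\phi$ is tangential and $M\ge100$. For a segment $\sigma$ from $z$, let $\chi_\sigma$ be the integral of $a\,\de\zeta$ along $\sigma$, from the zero to $z$. Define
\[
\theta_\sigma=\max(0,1+r-\abs\sigma),\qquad
\chi=\frac{\sum_\sigma\theta_\sigma\chi_\sigma}{\sum_\sigma\theta_\sigma},\qquad Y=\chi\,\partial_\zeta .
\]
Only segments in $S(z)$ contribute, and the denominator is at least $1$. The field $Y$ does not depend on the choice of natural coordinate.

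Each segment deforms with $z$. As it does, $\abs\sigma$ is $1$-Lipschitz and $\de\chi_\sigma=a\,\de\zeta$. Conversely, if $z_k\to z$, a limit of segments in $S(z_k)$ has no zero in its interior, since otherwise its length would be at least $r(z)+M$. So $Y$ is locally Lipschitz away from the zeros. Where $r<M/2-1$ we have $Y=X_i$, by Lemma \ref{lem:count}(a). Thus $Y$ is Lipschitz on $C$, and $\omega_Y$ is supported in $\{r\ge M/2-1\}$.

\begin{lem}\label{lem:Y}
For every $R>0$,
\[
\int_{r\le R}W^2\abs{\omega_Y}^2\lesssim\sum_{\ell_\gamma\le2R+2}(\ell_\gamma/M)^5\,\ell_\gamma^{-1/2}\,\e^{-4\ell_\gamma}\abs{\dot Z_\gamma}^2 .
\]
If $R\le M$, then also $\int_{r\le R}\abs{\omega_Y}^2\lesssim M\sum_{\ell_\gamma\le2R+2}\abs{\dot Z_\gamma}^2$.
\end{lem}

\begin{proof}
Almost everywhere
\[
\omega_Y=a\,\de\zeta-\de\chi=\frac{\sum_{\sigma\in S(z)}(\chi-\chi_\sigma)\,\de\theta_\sigma}{\sum_\sigma\theta_\sigma}.
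\]
At most one angle between consecutive members of $S(z)$ exceeds $\pi$. So any two members are joined by a chain of the triangles of \S\ref{sec:flat}. Across a triangle with base $\gamma$, the value $\chi_\sigma$ changes by $\pm\dot Z_\gamma$. With Lemma \ref{lem:count}(b) this gives
\[
\abs{\omega_Y(z)}^2\lesssim(1+r/M)^3\sum\abs{\dot Z_\gamma}^2,
\]
summed over the triangles with apex $z$. Their bases have $\ell_\gamma\le2r+2$.

Now fix $\gamma$, of length $\ell$, and develop it into the plane. A triangle with base $\gamma$ is determined by the position of its apex in the plane, and the map from this position to $C$ preserves area locally. So we may integrate over the plane. In elliptic coordinates the other two sides satisfy
\[
d_1+d_2=\ell\cosh\mu,\qquad d_1-d_2=\ell\cos\vartheta,
\]
and the area element is $d_1d_2\,\de\mu\,\de\vartheta$. Since $d_1,d_2\in[r,r+1)$, the angle $\vartheta$ lies in a set of measure $O(1/\ell)$, and $2r=\ell\cosh\mu+O(1)$. The coefficient of $\abs{\dot Z_\gamma}^2$ in the first integral is therefore at most a constant times
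\[
(\ell/M)^5\int_0^\infty(\cosh\mu)^6\,\e^{-4\ell\cosh\mu}\,\de\mu\lesssim(\ell/M)^5\,\ell^{-1/2}\e^{-4\ell}.
\]
If $R\le M$, the apexes with $r\le R$ fill an area $O(M)$. This gives the second bound.
\end{proof}

To get constants independent of the surface, we cut $Y$ off before long saddle connections enter.

\begin{lem}\label{lem:X}
There is a Lipschitz vector field $X$, equal to $X_i$ within distance $M/2-1$ of each zero $z_i$, such that
\[
\int_CW^2\abs{\omega_X}^2\lesssim M^{-1/2}\e^{-4M}\norm a^2,\qquad\int_C\abs{\omega_X}^2\lesssim M\norm a^2 .
\]
\end{lem}

\begin{proof}
Let $\kappa(r)$ be $1$ for $r\le0.6M$, $0$ for $r\ge0.7M$, and linear in between. For $X=\kappa Y$ we have
\[
\omega_X=\kappa\,\omega_Y+(1-\kappa)a\,\de\zeta-\chi\,\de\kappa .
\]
The first term obeys both bounds, by Lemma \ref{lem:Y} with $R=0.7M$ and Lemma \ref{lem:sumperiods}. Where $r\le0.7M$, every segment in $S(z)$ is shorter than $M$. So \eqref{eq:hardy} gives $\int_{r\le0.7M}\abs\chi^2\le45M^2\norm a^2$. The other two terms thus have $L^2$ norm $O(\norm a)$. They are supported where $r\ge0.6M$, and there $W^2\lesssim\e^{-4.8M}$.
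\end{proof}

\section{Lower bounds}\label{sec:lower}

Fix $\phi_0\ne0$ and $\dot\phi_0$ with $\gsf_{\phi_0}(\dot\phi_0)<\infty$. In this section we take $(\phi,\dot\phi)=(t\phi_0,t\dot\phi_0)$ with $t$ large, and constants may depend on everything except $t$. Let $X$ be a smooth minimizer in \eqref{eq:formula}, and let $\omega=\omega_X$. Since $c-1\ge1-1/c$, Lemma \ref{lem:wlower} gives
\begin{equation}\label{eq:coercive}
\int_C(1+r)^{-1}\e^{-8r}\abs\omega^2+\int_{r\le1}r^{-1/2}\abs q^2\lesssim\delta .
\end{equation}

\begin{lem}\label{lem:lower}
For each fixed saddle connection $\gamma$ and all large $t$, we have $\delta\gtrsim\ell_\gamma^{-1/2}\e^{-4\ell_\gamma}\abs{\dot Z_\gamma}^2$.
\end{lem}

\begin{proof}
\textbf{The ends.} Lift $\gamma$ to $\Sigma$. Let $U$ be the disk of radius $1$ about one of its endpoints, and let $f$ be the primitive of $\omega$ on $U$ which vanishes at the center. We claim that
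\begin{equation}\label{eq:ends}
\int_{\partial U}\abs f^2\,\abs{\de\zeta}\lesssim\delta .
\end{equation}
The trace and Poincar\'e inequalities, with \eqref{eq:coercive}, give this for $f$ minus its mean on $\partial U$. Write $\zeta=r\e^{\I\theta}$. The $r$-derivative of the circular mean of $f$ is the circular mean of $2\e^{-\I\theta}f_{\bar\zeta}=2\e^{-\I\theta}q$. So the mean on $\partial U$ is at most a constant times
\[
\int_U\frac{\abs q}r\le\Bigl(\int_Ur^{-1/2}\abs q^2\Bigr)^{1/2}\Bigl(\int_Ur^{-3/2}\Bigr)^{1/2}\lesssim\delta^{1/2}.
\]
This proves \eqref{eq:ends}.

\textbf{The middle.} Develop $\gamma$ onto the interval $[0,\ell]$ of the $x$-axis. Put $m=\min(x,\ell-x)$ and $k=\min(m,\sqrt m)$. For a small fixed $\epsilon$, the trapezoid $0\le y\le\min(m,\epsilon\ell)$ maps to $C$ by a local isometry, and meets the zeros only at the ends of $\gamma$. Up to scale this map is independent of $t$, so its multiplicity is bounded. For large $t$ the trapezoid contains the curves $\gamma_s=\{y=sk(x)\}$, $0\le s\le1$. On these curves $r\le\sqrt{m^2+m}\le m+\half$.

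By \eqref{eq:periods}, $\int_{\gamma_s}\omega=\dot Z_\gamma$. The curve $\gamma_s$ leaves $U$ at the point of argument $\arctan s$, and outside the two end disks it has $m\ge\half$. Average over $s$, and use \eqref{eq:ends}, the Cauchy--Schwarz inequality and \eqref{eq:coercive}:
\begin{align*}
\abs{\dot Z_\gamma}&\lesssim\delta^{1/2}+\int_{m\ge1/2}\int_0^k\frac{\abs\omega}k\,\de y\,\de x\\
&\lesssim\delta^{1/2}+\delta^{1/2}\Bigl(\int_{m\ge1/2}\frac{m\,\e^{8m}}k\,\de x\Bigr)^{1/2}
\lesssim\bigl(\delta\,\ell^{1/2}\e^{4\ell}\bigr)^{1/2}.\qedhere
\end{align*}
\end{proof}

The next lemma shows that the hypothesis on $\dot\phi$ in Theorem \ref{thm:main} is needed.

\begin{lem}\label{lem:nontangential}
If $\dot\phi_0$ is not tangential, then for large $t$ the difference $\delta$ is bounded below by a negative power of $t$.
\end{lem}

\begin{proof}
Near some zero we have $\phi_0=z^n\de z^2$ and $\dot P_0=\sum c_jz^j$, with $c_j\ne0$ for some $j\le n-2$. The disk $r<1$ about this zero is $\abs z<\epsilon$, where $\epsilon\asymp t^{-1/(n+2)}$. On it $1-1/c\gtrsim1$, and $c\abs P\ge\half\e^{2u}\gtrsim1$. Writing $X=\psi\,\partial_z$, we get from \eqref{eq:formula}
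\[
\int_{\abs z<\epsilon}\bigl(\abs{\dot P_0-nz^{n-1}\psi-2z^n\psi_z}^2+\abs{\psi_{\bar z}}^2\bigr)\de x\,\de y\lesssim\delta .
\]
Put $k=j+1-n\le-1$ and $s=\abs z$, and let $f(s)z^k$ be the $k$th Fourier mode of $\psi$. Then $f(0)=0$. The second term gives $\int_0^\epsilon\abs{f'}^2s^{2k+1}\de s\lesssim\delta$, so both $\int_0^\epsilon\abs{f'}^2\de s$ and $\sup\abs f^2$ are $O(\delta)$. The $j$th mode in the first term is $(c_j-(n+2k)f-sf')z^j$. Hence $\abs{c_j}^2\epsilon^{2j+2}\lesssim\delta$.
\end{proof}

\section{The estimate on the Hitchin section}\label{sec:final}

We now prove Theorem \ref{thm:main}.

\textbf{Part (i).} The weights in \eqref{eq:formula} are positive. If $\delta=0$, then the minimizer is holomorphic and $\dot\phi=\cL_X\phi$. As $C$ has no nonzero holomorphic vector field, this forces $\dot\phi=0$. So $\delta>0$.

Take $X=0$ in \eqref{eq:max}, and use Lemma \ref{lem:rough} and \eqref{eq:mass}. This gives
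\begin{equation}\label{eq:roughmetric}
\gsf_\phi(\dot\phi)\le3(1+16M^{-2})\,g_\phi(\dot\phi).
\end{equation}
By \eqref{eq:bessel} this proves (i) for $M\le100$. For $M\ge100$, insert the field of Lemma \ref{lem:X} into \eqref{eq:formula}. By Lemma \ref{lem:wupper} and \eqref{eq:roughmetric}, we get $\delta\lesssim M^{-1/2}\e^{-4M}g_\phi(\dot\phi)$.

\textbf{Part (iii).} The ratio $\gsf/g$ is unchanged when the tangent vector is rescaled, so we work with $(t\phi,t\dot\phi)$. Then lengths and periods are proportional to $\sqrt t$, and $\gsf$ is proportional to $t$. For large $t$, insert $Y$ into \eqref{eq:formula} and apply Lemmas \ref{lem:wupper} and \ref{lem:Y} with $R=\max r$. With constants depending on $\phi$, we get
\[
\delta\lesssim\sum\ell_\gamma^{-1/2}\e^{-4\ell_\gamma}\abs{\dot Z_\gamma}^2,
\]
summed over a finite set of saddle connections independent of $t$. Since $\delta>0$, some $\dot Z_\gamma$ is nonzero. This bound, Lemma \ref{lem:lower} and \eqref{eq:roughmetric} give $\delta/g\asymp t^{-1/4}\e^{-4L\sqrt t}$ for large $t$.

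As $t\to0$, the value $g_{t\phi}(\dot\phi)$ tends to $g_0(\dot\phi)>0$, while $\gsf_{t\phi}(\dot\phi)=t^{-1}\gsf_\phi(\dot\phi)$. So $\delta/g\asymp t^{-1}$ for small $t$. In between, $\delta/g$ is continuous and positive. By \eqref{eq:bessel} this proves (iii).

\textbf{Part (ii).} Divide \eqref{eq:formula} for $(t\phi,t\dot\phi)$ by $\gsf_{t\phi}(t\dot\phi)$. For fixed $X$, the quotient depends on $t$ only through $c$. By Lemma \ref{lem:monotone} both weights decrease strictly with $t$. If $s<t$, the minimizer for $s$ is a competitor for $t$ with strictly smaller value. Hence $\delta/\gsf$ decreases strictly. Its limits are given by (iii). \qed

\section{The estimate on the regular locus}\label{sec:full}

Finally we prove Theorem \ref{thm:full}. In this section constants may depend on the genus. We fix a point of $\cM'$. In natural coordinates its energy density satisfies $1\le\rho\le c$, by Lemma \ref{lem:dominate}.

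\subsection{Representatives}
Away from the zeros, $N$ and $\abs\phi$ induce a flat metric $h_\infty$ on $\cE$, with connection $\nabla^\infty$. Near a zero, a flat unit section of $N$ gives a holomorphic frame of $\cE$ in which $\Phi$ has the form \eqref{eq:section} and $h_\infty=\diag(\abs P^{-1/2},\abs P^{1/2})$. In this frame the flat unit eigenvectors are, up to a constant phase,
\begin{equation}\label{eq:eigen}
e=2^{-1/2}\bigl(P^{1/4},P^{-1/4}\bigr),\qquad\Phi e=\sqrt P\,e .
\end{equation}
Write $\nabla-\nabla^\infty=\Psi\,\de z$. In the same frame $\Psi-(P_z/4P)H$ is smooth. In natural coordinates
\begin{equation}\label{eq:Psi}
\nabla_\zeta\Phi=[\Psi,\Phi],\qquad\nabla_{\bar\zeta}\Psi=[\Phi,\Phi^\dagger].
\end{equation}

Along a horizontal path, the frames of flat eigenvectors have constant transition matrices, and in them the Higgs field varies by $a\varphi$. The change of frame \eqref{eq:eigen} has logarithmic derivative $(\dot P/4P)H=\half aH$. So the horizontal lift of $\dot\phi$ is represented by
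\begin{equation}\label{eq:horizontal}
a\varphi-D''(\half\kappa aH),
\end{equation}
where $\kappa$ is a cutoff equal to $1$ near the zeros; compare \cite{Moc23}.

Let $v$ be the tangent vector determined by $(\dot\phi,\dot\phi')$. Choose Lipschitz fields $X$ and $X'$ which equal $X_i$ and $X_i'$ near each zero. Primed quantities refer to $\dot\phi'$ and $X'$. Put $\xi=\psi\Phi$ and $\xi'=\psi'\Phi$. Near a zero $\psi P_z/2P=a-\psi_z$, so $\psi\Psi-\half\kappa aH$ is Lipschitz on $C$. We may therefore replace \eqref{eq:horizontal} by $a\varphi-D''(\psi\Psi)$. Also, $\overline{\nu'}$ is Dolbeault cohomologous to $\bar p'\,\de\bar\zeta$, which acts on $\cE$ as $\bar p'\Phi\,\de\bar\zeta$. Expanding with \eqref{eq:Psi}, we find that $v$ is represented by the closed form
\begin{equation}\label{eq:rep}
D'\xi+b,\qquad b=p\,\Phi\,\de\zeta+(q\Psi+\bar p'\Phi)\,\de\bar\zeta .
\end{equation}

We will also use the function $f=\log\abs e_h^2$, where $e$ is the flat unit eigenvector with eigenvalue $\lambda$. It is well defined on $\Sigma$ away from the ramification points. In a natural coordinate with $\de\zeta=\lambda$ we have $\Phi e=e$ and $\nabla_\zeta e=\Psi e$, so
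\begin{equation}\label{eq:f}
f_\zeta=\langle\Psi e,e\rangle/\abs e^2 .
\end{equation}

\subsection{Large threshold}
Assume $M\ge100$. In natural coordinates write $\Psi=\eta\Phi+\Psi^\perp$, with $\eta=\half\tr(\Psi\Phi)$. Then $\Psi^\perp$ anticommutes with $\Phi$.

\begin{lem}\label{lem:eta}
Where $r\ge M/2-1$ we have
\[
\abs{\Phi-\Phi^\dagger}+\abs{\Psi^\perp}\lesssim W,\qquad\abs\eta\lesssim M^{-1}\e^{-4M}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:wupper}, $\abs{\Phi-\Phi^\dagger}^2=4(\rho-1)\lesssim W^2$ where $r\ge2$. Put $B=\nabla_\zeta\Phi=2\Psi^\perp\Phi$. From \eqref{eq:hitchin},
\[
2(\rho-1)_{\zeta\bar\zeta}=\abs B^2+\abs{[\Phi,\Phi^\dagger]}^2,\qquad\nabla_{\bar\zeta}B=[[\Phi,\Phi^\dagger],\Phi]=O(W).
\]
Integrating the first identity against a cutoff shows that $B$ has $L^2$ norm $O(W)$ on unit disks. The curvature is bounded, so the connection form is bounded in a radial unitary gauge. Interior $L^p$ estimates for $\bar\partial$, applied to the second identity, now give $\abs B\lesssim W$. This bounds $\Psi^\perp=\half B\Phi$.

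The quadratic differential $\eta\phi=\half\tr(\Psi\Phi)\,\de z^2$ is holomorphic by \eqref{eq:Psi}. It has no poles, because the singular part of $\Psi$ is diagonal. So $\re(\eta\lambda)$ is a harmonic form on $\Sigma$. The vector $e'=\Psi^\perp e$ has $\Phi e'=-e'$, whence $-2\langle e',e\rangle=\langle(\Phi-\Phi^\dagger)e',e\rangle$. By \eqref{eq:f}, the form
\[
\alpha=2\re(\eta\lambda)-\de f
\]
is therefore $O(W^2)$ where $r\ge M/2-1$. In polar coordinates about the zeros, its squared $L^2$ norm on this region is $O(\e^{-8M})$.

On each disk $r<M/2-1$ of $\Sigma$, replace $f$ by the harmonic extension of its boundary values. Then $\alpha$ becomes the differential of a harmonic function on the disk. The tangential derivative of that function is $O(M^{-1}\e^{-4M})$ on a boundary circle of length $O(M)$. By Fourier series its Dirichlet energy is $O(\e^{-8M})$. A harmonic form has the least norm in its cohomology class, so $\norm\eta\lesssim\e^{-4M}$.

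Every essential loop on $C$ has a shortest representative made of saddle connections, and so has length at least $M$. Flat disks of radius $M/4$ are thus embedded. The mean value inequality on such a disk gives the bound on $\abs\eta$.
\end{proof}

Take $X$ and $X'$ from Lemma \ref{lem:X}, and add $D''\xi'^\dagger$ to the form \eqref{eq:rep}. By \eqref{eq:pythagoras},
\[
g(v)\le\norm{b+D''\xi'^\dagger}^2-\norm{D''\xi}^2 .
\]
Here $\norm{D''\xi}^2=8\int\rho\abs q^2$ and $\norm{D''\xi'^\dagger}^2=\norm{D'\xi'^\dagger}^2=8\int\rho\abs{q'}^2$. Put $m=q\eta+\bar p'$. The pointwise inner product of $b$ with $D''\xi'^\dagger$ is
\[
p\psi'\tr\bigl(\Phi[\Phi,\Phi^\dagger]\bigr)+\tr\bigl((q\Psi+\bar p'\Phi)(\psi'_\zeta\Phi+\psi'[\Psi,\Phi])\bigr)=2m\psi'_\zeta .
\]
Hence
\[
\tfrac18g(v)\le\int_C\Bigl(\rho\bigl(\abs p^2-\abs q^2+\abs{q'}^2\bigr)+\half\abs{m\Phi+q\Psi^\perp}^2+2\re(m\psi'_\zeta)\Bigr).
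\]

We have $\rho-1=O(W^2)$, and by Lemma \ref{lem:eta} also $\langle\Psi^\perp,\Phi\rangle=\tr\Psi^\perp(\Phi^\dagger-\Phi)=O(W^2)$. So we may replace $\rho$ by $1$ and the middle term by $\abs m^2$, with pointwise error $O\bigl(W^2(\abs\omega^2+\abs{\omega'}^2)\bigr)$. Next use \eqref{eq:stokes}, and its special case $\int\abs{q'}^2=\int\abs{\psi'_\zeta}^2$. Since $m+\overline{\psi'_\zeta}=\bar a'+q\eta$, we obtain
\[
\tfrac18g(v)\le\norm a^2+\norm{\bar a'+q\eta}^2+O\Bigl(\int_CW^2\bigl(\abs\omega^2+\abs{\omega'}^2\bigr)\Bigr).
\]
By Lemmas \ref{lem:X} and \ref{lem:eta}, $\norm{q\eta}\lesssim M^{-1/2}\e^{-4M}\norm a$. Lemma \ref{lem:X} also bounds the last term. Therefore
\begin{equation}\label{eq:large}
g(v)\le\bigl(1+O(M^{-1/2}\e^{-4M})\bigr)\gsf(v)\qquad(M\ge100).
\end{equation}

\subsection{Small threshold}
Assume $M\le100$, and let $\cA=\{0.3M\le r\le0.4M\}$. By Lemma \ref{lem:rough}, $\abs\Phi\lesssim M^{-1}$ where $r\ge M/5$.

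\begin{lem}\label{lem:L1}
We have $\int_\cA\abs\Psi\lesssim1$.
\end{lem}

\begin{proof}
The eigenprojections $\half(1\pm\Phi)$ are $O(M^{-1})$ on $\cA$. So it suffices to show that $\abs{\Psi e}/\abs e$ has integral $O(M)$ over $\varpi^{-1}\cA$. By \eqref{eq:f}, $\abs{\Psi e}^2/\abs e^2=\abs{f_\zeta}^2+\beta^2$, where $\beta\abs e$ is the length of the part of $\nabla_\zeta e$ orthogonal to $e$. From \eqref{eq:hitchin},
\[
f_{\zeta\bar\zeta}=\beta^2+\abs{\Phi^\dagger e}^2/\abs e^2-1\ge\beta^2,
\]
because $\langle\Phi^\dagger e,e\rangle=\abs e^2$. By \eqref{eq:eigen}, $f+\log\abs s$ is smooth near a ramification point, where $s=\sqrt z$. Thus $\Delta f$ is a positive measure minus $4\operatorname{genus}(C)-4$ atoms of mass $2\pi$, and its total variation is $O(1)$. In particular $\int_\Sigma\beta^2\lesssim1$, so $\beta$ has integral $O(M)$ over $\varpi^{-1}\cA$.

For $\de f$ we use the truncation argument of \cite{BG}. Identify one of the disks $r<M/2$ of $\Sigma$ with the Euclidean unit disk, by rescaling $s$. Subtract a constant from $f$ so that its median on this disk is zero. Testing $\Delta f$ against the truncation $f_k=\max(-k,\min(f,k))$ gives $\int_\Sigma\abs{\de f_k}^2\lesssim k$. The Sobolev inequality on the disk gives $\norm{f_k}_{L^4}^4\lesssim k^2$, so the set $\{\abs f\ge k\}$ has area $O(k^{-2})$ there. Hence on the disk
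\[
\int_{\abs f<1}\abs{\de f}\lesssim1,\qquad\int_{k\le\abs f<2k}\abs{\de f}\lesssim k^{-1/2}.
\]
Summing over $k=1,2,4,\dots$ bounds the $L^1$ norm of $\de f$ on the unit disk. Returning to the metric $\abs\phi$ multiplies this norm by $O(M)$.
\end{proof}

Let $X$ be $X_i$ near each zero, cut off linearly in $r$ across $\cA$, and define $X'$ in the same way. By \eqref{eq:hardy} and the mean value inequality,
\[
\norm p\lesssim\norm a,\qquad\norm{p'}\lesssim\norm{a'},\qquad\sup\abs q\lesssim M^{-1}\norm a .
\]
Also $p$ and $p'$ vanish for $r<0.3M$, and $q$ is supported in $\cA$.

Now let $v$ denote the harmonic representative. Rescale a disk of radius $M/10$ about a point of $\cA$ to unit size. The Higgs field and the curvature become bounded, so in a radial gauge $v$ solves a Cauchy--Riemann system with bounded coefficients. Interior estimates give $\sup_\cA\abs v\lesssim M^{-1}\norm v$. Since $v$ is orthogonal to the images of $D'$ and $D''$, formula \eqref{eq:rep} and Lemma \ref{lem:L1} give
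\[
\norm v^2=\langle b,v\rangle_{L^2}\lesssim M^{-1}\bigl(\norm a+\norm{a'}\bigr)\norm v+M^{-2}\norm a\,\norm v .
\]
Therefore
\begin{equation}\label{eq:small}
g(v)\lesssim M^{-4}\gsf(v)\qquad(M\le100).
\end{equation}

\subsection{Summing up}
Together, \eqref{eq:large}, \eqref{eq:small} and \eqref{eq:bessel} give the upper bound in Theorem \ref{thm:full}.

The lower bound follows by duality. The form \eqref{eq:Omega} vanishes on two vertical vectors, since their representatives have type $(0,1)$. It vanishes on two horizontal vectors: on the support of $\kappa$ the form \eqref{eq:horizontal} has off-diagonal $(1,0)$ part and diagonal $(0,1)$ part, and elsewhere it has type $(1,0)$. On a horizontal and a vertical vector its value is $8\int a\bar p'=8\int a\bar a'$. So $\Omega$ is an isometry from $T\cM'$ to $T^*\cM'$ for $\gsf$, as it is for $g$. Passing to dual norms therefore turns $g\le k\gsf$ into $g\ge k^{-1}\gsf$.

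\subsection{Optimality}
As $M\to\infty$, optimality follows from Theorem \ref{thm:main}(iii). For $M\to0$, assume that the genus is at least $3$. Choose $\phi$ with simple zeros, two of its zeros $z_1,z_2$, and a line bundle $S$ with $S^2=K_C(-z_1-z_2)$. Then $\deg S>0$. Factor $\phi=\beta_0\gamma_0$, where $\gamma_0\in H^0(S^{-2}K_C)$ vanishes at $z_1$ and $z_2$. For $\alpha\in H^0(K_C)$ and $\beta\in H^0(S^2K_C)$ put
\[
x(\alpha,\beta)=\left(S\oplus S^{-1},\begin{pmatrix}\alpha&\beta\\\gamma_0&-\alpha\end{pmatrix}\right).
\]
The only line subbundle of nonnegative degree is $S$, and it is not invariant. So $x$ is a smooth map to $\cM$. Scaling the Higgs field by $\tau>0$ takes $x(\alpha,\beta)$ to $x(\tau\alpha,\tau^2\beta)$. Scaling does not change $N$, so it has horizontal orbits, and it preserves both the horizontal distribution and the vertical part of $\gsf$.

Fix $\alpha$ with $\alpha(z_1)\ne0$. We claim that the path $s\mapsto x(\alpha,s^2\beta_0)$ is not horizontal for all large $s$. If it were, then by scaling so would be $\epsilon\mapsto x(\epsilon\alpha,\beta_0)$ for small $\epsilon\ge0$. The involution $\varphi\mapsto-\varphi$ preserves $\pi$ and the horizontal distribution, and it fixes $x(0,\beta_0)$. By uniqueness of horizontal lifts it would fix $x(\epsilon\alpha,\beta_0)$. But the eigenvalue $\epsilon\alpha(z_1)$ of $\varphi$ on the fiber $S_{z_1}$ is an isomorphism invariant, and the involution changes its sign. This proves the claim.

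So some velocity vector $v\in T\cM'$ of this path has nonzero vertical part. Let $v_\tau$ be its image under scaling by $\tau$. Then $\gsf(v_\tau)$ is bounded below as $\tau\to0$. On the other hand $v_\tau$ is the image of $(0,2\tau^2s\beta_0)$ under $\de x$, at a point tending to $(0,0)$. Hence $g(v_\tau)=O(\tau^4)$. Since $M$ is proportional to $\tau$, the ratio $\gsf(v_\tau)/g(v_\tau)$ is at least a constant times $M^{-4}$. This completes the proof of Theorem \ref{thm:full}. \qed

\end{document}
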